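\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sU}{\mathscr U}
\newcommand{\s}{\mathsf s}
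\newcommand{\st}{\mathsf t}
\newcommand{\tB}{\widetilde B}
\newcommand{\cz}{\check z}
\newcommand{\tr}{\mathrm{trop}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Positivity and mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth affine cluster variety defined by a quiver of full rank, we identify the wrapped Fukaya category with the category of coherent sheaves on the Fock--Goncharov dual stack. Nothing is assumed about the mutation class. The same holds for a skew-symmetrizable seed if both sides are smooth and either there is a reddening sequence or the cluster variables generate.

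In particular, for every simply connected semisimple group, the moduli of decorated local systems on an unpunctured marked surface is homologically mirror to the pinned moduli for the Langlands dual group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cluster varieties come in Fock--Goncharov dual pairs \cite{FG09,GHK,GHKK}, and the members of a pair are expected to be homologically mirror. Gammage and Le \cite{GLe} proved this for truncations which omit a locus of codimension two, and Hacking and Keating \cite{HK} treated log Calabi--Yau surfaces. In higher dimension, the omitted locus has been reached under combinatorial conditions on the quiver. Hlavinka \cite{Hl} treated acyclic seeds. Hu and Shende treated the sink-recurrent seeds \cite{HS1}, and then the larger class of sub-peelable seeds \cite{HS2}. These are the principal submatrices of matrices which can be emptied by mutating and by deleting sinks or sources; they include the Fock--Goncharov seeds for $\mathrm{SL}_n$.

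In this article we remove the condition on the quiver. We do not decompose the variety, and we do not induct. Instead we compute the wrapped Floer cohomology of the positive real locus, and show that this one Lagrangian and finitely many translates generate.

Let us fix notation. A seed is an integer matrix $\tB=\binom BC$ with $m$ columns and $n$ rows, where $BD=-DB^{\mathsf T}$ for some positive diagonal matrix $D=\operatorname{diag}(d_k)$. It has \emph{full rank} if its rank is $m$. We write $\sU(\tB)$ for the upper cluster algebra, with the frozen variables inverted, and $\cA(\tB)=\Spec\sU(\tB)$. Given a full rank seed, choose a nonsingular $n\times n$ integer matrix $E$ whose first $m$ rows are $-\tB^{\mathsf T}$, and let $\tB_E^\vee$ consist of its first $m$ columns. The mirror is the stack
\begin{equation}\label{eq:mirror}
 \cX(\tB^\vee)=\bigl[\cA(\tB_E^\vee)/\Hom(\operatorname{coker}E,\C^*)\bigr].
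\end{equation}
It is independent of $E$, and is the mirror used in \cite{HS1,HS2}; see \cite[Proposition 3.10]{HS1}. We write $L_+\subset\cA(\tB)$ for the locus where the cluster variables are real and positive.

A smooth affine variety carries the Liouville structure induced by a closed embedding in affine space. We write $\Fuk$ for the split-closed wrapped Fukaya category of this structure, over $\C$, graded by the logarithmic volume form. In the sink-recurrent case this is the category of \cite{HS1}, by Appendix B of that article. We write $\Coh$ for the bounded derived category.

\begin{theorem}\label{thm:main}
Let $\tB$ have full rank, with $B$ skew-symmetric, and suppose that $\cA(\tB)$ is smooth and of finite type. Then $\cX(\tB^\vee)$ is a smooth Deligne--Mumford stack of finite type, and there is an equivalence
\[
 \Fuk\bigl(\cA(\tB)\bigr)\simeq\Coh\bigl(\cX(\tB^\vee)\bigr),\qquad L_+\longmapsto\cO.
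\]
Every seed determines an exact Lagrangian torus, whose rank one local systems go to the skyscraper sheaves of the points of the corresponding cluster chart. If $\cX(\tB^\vee)$ is a scheme, then also $\Fuk(\cX(\tB^\vee))\simeq\Coh(\cA(\tB))$.
\end{theorem}

Neither hypothesis on the quiver can be omitted. Smoothness and finite type are needed to define the left side. For the seed $\tB=(0)$, which is not of full rank, one has $\cA=\C^*$, while the mirror stack of \cite{HS1} is $[\{ab=1+z,\ z\ne0\}/\C^*]$. That stack has a point with stabilizer $\C^*$, so its derived category has no single split-generator, unlike $\Fuk(\C^*)$.

\begin{theorem}\label{thm:sym}
The conclusions of Theorem \ref{thm:main} hold for a full rank skew-symmetrizable seed, provided that $\cA(\tB)$ and $\cA(\tB^\vee_E)$ are smooth and of finite type, and one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
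\item $B$ has a reddening sequence;
\item $\sU(\tB)$ and $\sU(\tB^\vee_E)$ are generated by cluster variables and inverses of frozen variables.
\end{enumerate}
\end{theorem}

Sub-peelable seeds have reddening sequences and give smooth varieties on both sides \cite{HS2}, so the equivalences of \cite{HS1,HS2} fall under (a). We have not been able to remove the alternative (a)/(b) when $B$ is not skew-symmetric. Our proof would do so given the broken line convexity conjecture of \cite[Section 8]{GHKK}, which is a theorem of Keel and Yu \cite{KY} in the skew-symmetric case. Also, we match the coordinates on each cluster chart only up to a translation, and we do not discuss the torus equivariance established in \cite{HS2}.

The proof has three steps. First, a Laurent polynomial with positive coefficients has no zeros near $L_+$, even at infinity. This lets us choose a K\"ahler form which is toric near $L_+$, so that $L_+$ wraps like a section of a toric variety. Its chords are indexed by a lattice and all have degree zero.

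Second, a compact torus in a cluster chart maps the wrapped Floer ring to Laurent polynomials, by counting triangles. We never list these triangles. The argument principle, applied to theta functions, bounds their boundary classes, and a deformation gives the leading term. This suffices to recover the exchange relations and to identify the ring. Third, Calabi--Yau duality shows that the resulting subcategory is a direct summand, and the Fukaya category is indecomposable.

Several ingredients are adapted from earlier work. The wrapping, including the device of discarding subdominant monomials, follows Abouzaid's treatment of toric varieties \cite{Ab1}. Pascaleff \cite{Pas} computed the wrapped Floer ring of a section in dimension two. Moving a torus fiber onto an intersection point is a standard argument of family Floer theory \cite{Ab2}, and our use of the argument principle is an archimedean analogue of the convexity in \cite{KY}. The closest precedent for the whole strategy is Pomerleano's \cite{Pom}. For a maximally degenerate variety with a normal crossing anticanonical compactification and a ``homological section'', he shows that the Fukaya category is a crepant categorical resolution of $\Spec SH^0$. We do not need such a compactification, and we construct the section and compute the ring.

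We turn to examples. Full rank locally acyclic cluster varieties are smooth and of finite type \cite{Mu}, which gives:

\begin{corollary}
Homological mirror symmetry holds for every locally acyclic quiver of full rank.
\end{corollary}

Next, let $S$ be a compact connected oriented surface with nonempty boundary, without punctures, and with a marked point on every boundary component; if $S$ is a disk, assume at least three marked points. Let $G$ be simply connected and semisimple, with adjoint Langlands dual $G^\vee$. Let $\cA^\times_{G,S}$ be the moduli of boundary-generic decorated twisted local systems, and $\cP_{G^\vee,S}$ the moduli of framed local systems with pinnings \cite{FG06,GS}. The following was known for $G=\mathrm{SL}_n$ \cite{HS2} and for disks \cite{HS1}.

\begin{corollary}\label{cor:FG}
$\Fuk(\cA^\times_{G,S})\simeq\Coh(\cP_{G^\vee,S})$ and $\Fuk(\cP_{G^\vee,S})\simeq\Coh(\cA^\times_{G,S})$.
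\end{corollary}

\begin{proof}
By \cite{GS,IOS,Sh}, there is a full rank seed with $\cA(\tB)=\cA^\times_{G,S}$, for which the coarse space of $\cX(\tB^\vee)$ is $\cP_{G^\vee,S}$, and whose dual mutable matrix is that of the simply connected cover of $G^\vee$. These moduli spaces are smooth, since a generic pair of decorated or pinned flags has trivial stabilizer. By Lemma \ref{lem:coeff}, $\cA(\tB_E^\vee)$ is smooth. The finite group in \eqref{eq:mirror} acts freely in codimension one by Lemma \ref{lem:basic}, and has smooth quotient, so it acts freely. Thus $\cX(\tB^\vee)=\cP_{G^\vee,S}$.

If $G$ is simply laced, apply Theorem \ref{thm:main}. In general, once $S$ has enough marked points, its Donaldson--Thomas transformation is a cluster transformation \cite{GS}; that is, $B$ has a reddening sequence. Adding a marked point glues on a triangle, and reddening sequences pass to principal submatrices \cite[Lemma 4.9]{CL}. So Theorem \ref{thm:sym}(a) applies to every $S$.
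\end{proof}

\section{A generation criterion}

Here we prove a variant of the automatic generation results of \cite{Gan2,Pom}, which needs no finiteness of morphism spaces over $HH^0$. We denote the diagonal bimodule of a dg category $\cC$ by $\cC$, and its bimodule dual by $\cC^!$.

\begin{proposition}\label{prop:gen}
Let $\cC$ be a smooth dg category with $\cC\simeq\cC^![n]$, such that $0$ and $1$ are the only idempotents of $HH^0(\cC)$. Let $\cB\subset\cC$ be a full subcategory with $\Perf\cB\simeq\Coh(\cY)$, where $\cY$ is the quotient stack of a smooth connected affine $n$-fold by a finite group. Let $V\subset\cY$ be an open subscheme whose complement has codimension at least two.

Suppose that for each closed point $y\in V$ there is a proper $\cC$-module $P$ restricting to $\cO_y$, such that $\Ext^*_\cC(P,P)\to\Ext^*(\cO_y,\cO_y)$ is an isomorphism. Then $\cB$ split-generates $\cC$.
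\end{proposition}

\begin{proof}
Induction $i_!$ from $\cB$-bimodules to $\cC$-bimodules is fully faithful, and commutes with duals of perfect bimodules. Let $\varepsilon:i_!\cB\to\cC$ be the composition map. The composite
\begin{equation}\label{eq:jac}
 i_!\cB\xrightarrow{\ \varepsilon\ }\cC\simeq\cC^![n]\xrightarrow{\ \varepsilon^!\ }i_!\cB^![n]
\end{equation}
is $i_!j$ for a unique $j:\cB\to\cB^![n]$. The bimodule $\cB^![n]$ is the pushforward of $\omega_\cY^{-1}$ along the diagonal. Since the group acts generically freely, $j$ is a section of $\omega_\cY^{-1}$.

Tensor \eqref{eq:jac} with the bimodule $\Hom_\C(P,P)$ and take $H^0$. The result is
\[
 \Ext^0(\cO_y,\cO_y)^*\longrightarrow\Ext^0_\cC(P,P)^*\cong\Ext^n_\cC(P,P)\longrightarrow\Ext^n(\cO_y,\cO_y).
\]
The last arrow is restriction, and the first is the dual of restriction. So the composite is nonzero, and $j(y)\ne0$. Thus $j$ has no zeros on $V$, hence none on $\cY$.

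It follows that $\varepsilon$ has a left inverse $\pi$. The nonzero idempotent $\varepsilon\pi\in HH^0(\cC)$ must be $1$. So $\varepsilon$ is an isomorphism, which says that $\cB$ split-generates.
\end{proof}

\begin{lemma}\label{lem:indec}
Let $X$ be a smooth connected affine $n$-fold, with a volume form having at most simple poles on a normal crossing compactification with ample boundary. Then $\cC=\Fuk(X)$ is smooth, $\cC\simeq\cC^![n]$, and $HH^0(\cC)$ has no idempotents besides $0$ and $1$.
\end{lemma}

\begin{proof}
For any Weinstein manifold, the category is smooth and Calabi--Yau, and $HH^*\cong SH^*$ as rings \cite{Gan1,CDGG}. By \cite[Theorem 1.1]{GP} there is a multiplicative spectral sequence converging to $SH^*(X)$, with first page $\bigoplus_vH^*(S_v)t^v$. Here $v$ runs over vectors of multiplicities along the boundary components, $S_v$ is a torus bundle over the corresponding open stratum, and $S_0=X$. The product is given by restriction and cup product, and the filtration by a positive linear function of $v$. The degree of $t^v$ is $2\sum_i(1-a_i)v_i$, where $a_i$ is the pole order of the volume form.

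Since $a_i\le1$, the first page vanishes in negative degrees. Therefore $\operatorname{gr}SH^0$ is a subring of $\bigoplus_vH^0(S_v)t^v$, a ring in which nonzero elements have nonzero squares. An element of $SH^0$ of exact filtration level $w>0$ thus has square of exact level $2w$, and is not idempotent. The part of level zero is $\C$.
\end{proof}

\section{Cluster algebra}

\subsection{Seed data}

To treat both directions of mirror symmetry together, we use seed data as in \cite{GHK,CMMM}. A \emph{datum} $\s$ consists of dual lattices $M,N$ of rank $n$, linearly independent $b_1,\dots,b_m\in M$, and linearly independent $e_1,\dots,e_m\in N$, such that $B_{jk}=\la b_k,e_j\ra$ is skew-symmetrizable. Its torus is $T=\Spec\C[M]$, with characters $z^q$.

The mutation $\s'=\mu_k\s$ has the same lattices, and
\[
 b'_k=-b_k,\quad e_k'=-e_k,\qquad b'_j=b_j+[B_{kj}]_+b_k,\quad e'_j=e_j+[-B_{jk}]_+e_k\quad(j\ne k).
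\]
Its torus $T'$ has characters $z'^q=z^q(1+z^{b_k})^{-\la q,e_k\ra}$. Mutating twice at $k$ returns $\s$, up to an automorphism of the lattice. We let $U=U(\s)$ be the ring of Laurent polynomials on $T$ which remain Laurent on these $m$ adjacent tori.

Call $\s$ \emph{saturated} if the $e_k$ are part of a basis. A full rank seed is such a datum, with $b_k$ the columns of $\tB$ and $e_k$ the first $m$ coordinate functions. Then $U=\sU(\tB)$ by \cite[Corollary 1.9]{BFZ}, so $U$ is invariant under mutation. Any datum becomes saturated on a finite index overlattice of $M$. Taking invariants of a finite group, $U$ is always invariant under mutation.

The dual datum $\s^\vee$ exchanges $M$ and $N$, and has $-e_k$ and $-b_k$ in place of $b_k$ and $e_k$. Its matrix is $B^{\mathsf T}$. Fix an overlattice $N^+\supset N$ on which it is saturated, so $N^+$ has a basis $p_1,\dots,p_n$ with $\la b_j,p_i\ra=-\delta_{ij}$. Put $\Gamma=N^+/N$ and $\check T=\Spec\C[N^+]$. The chart $\check T'$ corresponding to $\mu_k\s$ has characters
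\begin{equation}\label{eq:xmut}
 \cz'^{\,r}=\cz^r(1+\cz^{e_k})^{\la b_k,r\ra}\qquad(r\in N^+).
\end{equation}
Let $\check U$ be the ring of Laurent polynomials on $\check T$ which remain Laurent on the $m$ adjacent charts. It is the upper cluster algebra of the dual datum on $N^+$. We write
\[
 X=\Spec U,\qquad\check X=\Spec\check U,\qquad\cX=[\check X/\Hom(\Gamma,\C^*)].
\]
For a seed, taking $E$ to be the matrix of $N\to N^+$ recovers \eqref{eq:mirror}, since negating a seed does not change its upper cluster algebra.

For a Laurent polynomial $f$ on $T$ and $p\in N_\R$, let $f^\tr(p)$ be the maximum of $\la q,p\ra$ over the exponents $q$ of $f$. We use the same notation on $\check T$. Up to sign these are the values of monomial valuations. So they are unchanged by mutation, provided we transform $p\in N_\R$ and $q\in M_\R$ by
\begin{equation}\label{eq:tau}
 \tau(p)=p-[\la b_k,p\ra]_+e_k,\qquad\check\tau(q)=q+[\la q,e_k\ra]_+b_k.
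\end{equation}
The \emph{chambers} of $\s$ are
\[
 Q=\{p\in N_\R:\la b_k,p\ra\le0\ \text{for all }k\},\qquad\check Q=\{q\in M_\R:\la q,e_k\ra\ge0\ \text{for all }k\}.
\]
The $\cz^p$ with $p\in Q\cap N^+$ are the cluster monomials of $\check T$. Fix $q_+\in M$ in the interior of $\check Q$.

\begin{lemma}\label{lem:basic}
Suppose $X$ is smooth and of finite type.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $T=\{z^{q_+}\ne0\}$ is open in $X$. The complement of $T$ and the $m$ adjacent tori has codimension at least two. The invariant volume form of $T$ extends to a volume form $\Omega$ on $X$.
\item Each $e_k$ is primitive.
\item For each nonzero $p\in N_\R$ there is $f\in U$ with $f^\tr(p)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Any monomial lies in $U$ after multiplication by a high power of $z^{q_+}$. If a prime divisor missed the $m+1$ tori, a rational function with a pole along that divisor alone would contradict the definition of $U$. Mutation preserves the volume form.

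(ii) Let $e_k$ be $d$ times a primitive vector. Invert $z^q$, where $\la q,e_k\ra=0$ and $\la q,e_j\ra>0$ for $j\ne k$. The result is the hypersurface $xx'=(1+z^{b_k})^d$ over $\Spec\C[e_k^\perp]$, which is singular if $d>1$.

(iii) The points violating the claim form a rational cone. A nonzero rational point of it would give a toric divisor with a center on $X$. But $\Omega$ has a pole along every toric divisor, and is regular on the smooth variety $X$.
\end{proof}

\begin{lemma}\label{lem:coeff}
For a full rank seed, whether $\cA(\tB)$ is smooth and of finite type depends only on $B$.
\end{lemma}

\begin{proof}
By \cite[Lemma 3.2]{HS1}, replacing the frozen block $C_0$ by $P_0B+Q_0C_0$, with $\det Q_0\ne0$, replaces the variety by a finite \'etale Galois cover. Take $C_0=\binom{I_m}0$ with $n$ rows, $P_0=\binom{-I_m}0$, and $Q_0$ with first $m$ columns $\tB$. The new block is $\binom0C$. So, up to torus factors, $\cA(\tB)$ is a finite \'etale cover of $\cA\binom B{I_m}$.
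\end{proof}

\subsection{Theta functions}

We recall what we need from \cite[Theorem 1.13 and Propositions 3.4, 3.6, 7.1]{GHKK}. Fix a generic point $q_0$ of $\check Q$. The theta function $\vartheta_q$, for $q\in M$, is a sum over broken lines. We run these backwards, as paths $\gamma:[0,\infty)\to M_\R$ with
\[
 \gamma(0)=q_0,\qquad\gamma'(t)=q+\textstyle\sum_kn_k(t)b_k .
\]
The $n_k(t)$ are nonincreasing, eventually zero, and integer valued. Where the velocity jumps by $\sum c_kb_k$, the path lies on the hyperplane $(\sum c_ke_k/d_k)^\perp$. Each broken line contributes a positive multiple of $z^{\gamma'(0)}$, and finitely many have a given value of $\gamma'(0)$.

Thus $z^{-q}\vartheta_q$ is a power series in the $z^{b_k}$, with nonnegative coefficients and constant term $1$. It depends only on $B$ and the numbers $\la q,e_k\ra$. It equals $1$ if $q\in\check Q$, and its terms involving only $z^{b_k}$ are
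\begin{equation}\label{eq:edge}
 (1+z^{b_k})^{[-\la q,e_k\ra]_+}.
\end{equation}
Under mutation, broken lines are transformed by $\check\tau$. If $\vartheta_q$ is a Laurent polynomial, then it lies in $U$, and is the theta function of $\mu_k\s$ with index $\check\tau(q)$. We write $\nu_\s(f)$ for the index of a theta function $f$ in the datum $\s$. Note that
\begin{equation}\label{eq:pointed}
 f^\tr(p)=\la\nu_\s(f),p\ra\qquad(p\in Q).
\end{equation}

The \emph{leading exponent} of a nonzero $a\in\C[N^+]$ is the exponent maximizing $\la q_0,\cdot\ra$. We will use two conditions.
\begin{itemize}
\item[($\Theta$)] Every $\vartheta_q$ is a Laurent polynomial.
\item[(D)] There is a finite set $\mathcal Q\subset M$, positively spanning $M_\R$, such that
\begin{equation}\label{eq:D}
 \vartheta_q^\tr(p)\le a^\tr(q)
\end{equation}
whenever $q\in\mathcal Q$ and $a\in\check U$ has leading exponent $p$.
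\end{itemize}

\begin{proposition}\label{prop:cluster}
Suppose $\check X$ is smooth and of finite type. If $B$ is skew-symmetric or has a reddening sequence, then $(\Theta)$ and \textup{(D)} hold. If $\check U$ is generated by cluster monomials, then $(\Theta)$ holds.
\end{proposition}

The conserved quantity in the next proof is the angular momentum of a broken line, used in rank two in \cite{CGMMRSW}.

\begin{lemma}\label{lem:momentum}
Suppose $\check X$ is smooth, and $\check U$ has finitely many generators $a_j$ for which $a_j^\tr$ is convex along every broken line. Then $(\Theta)$ holds.
\end{lemma}

\begin{proof}
The function $\phi=\max_ja_j^\tr$ is proper, by Lemma \ref{lem:basic}(iii) for $\check X$. Let $\gamma$ be a broken line for $\vartheta_q$. Then $\phi\circ\gamma$ is convex with eventual slope $\phi(q)$, so $\phi(\gamma(1))\le\phi(q_0)+\phi(q)$. Thus $\gamma(1)$ is bounded, independently of $\gamma$. Since
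\[
 \gamma(1)-q_0=q+\sum_kb_k\int_0^1n_k(t)\,dt,\qquad n_k(1)\le\int_0^1n_k(t)\,dt,
\]
the velocity $\gamma'(1)$ is bounded too.

Choose a skew form $\Lambda$ on $M_\R$ with $\Lambda(\cdot,b_k)=e_k/d_k$. This is possible because the $b_k$ are independent and $BD$ is skew-symmetric. The quantity $\Lambda(\gamma,\gamma')$ is constant on each segment and does not jump at bends. It is bounded at $t=1$, and at $t=0$ it equals
\[
 \Lambda(q_0,q)+\textstyle\sum_kn_k(0)\la q_0,e_k\ra/d_k .
\]
As $\la q_0,e_k\ra>0$, the $n_k(0)$ are bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
A cluster monomial $\cz^p$ has $\la b_k,p\ra\le0$ in its own chart. So its tropicalization has nondecreasing slope along broken lines in that chart, and hence in every chart. Lemma \ref{lem:momentum} gives the last assertion.

For the others we may assume principal coefficients. This is clear for ($\Theta$). In \eqref{eq:D} we may discard the terms of $a$ with exponents outside $p+\sum\Z e_k$, since the conditions defining $\check U$ are homogeneous. Then $\cz^{-p}a$ is a Laurent polynomial in the $\cz^{e_k}$. Both membership in $\check U$ and \eqref{eq:D} depend only on this polynomial, on $B$, and on the numbers $\la b_k,p\ra$ and $\la q,e_k\ra$. All values of these numbers occur for principal coefficients.

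Let $B$ be skew-symmetric. Keel and Yu \cite{KY} prove the following, as a consequence of their comparison with the scattering diagram of \cite{GHKK}. \emph{If a skew-symmetric cluster $\cX$-variety is open in its affinization, and the latter is smooth and of finite type, then the tropicalization of every regular function is convex along broken lines.} For principal coefficients we have $N^+=N$, and $\check X$ is the affinization of the $\cX$-variety. It is smooth and of finite type by Lemma \ref{lem:coeff}. The $\cX$-variety is open in it by \cite[Theorem 3.14]{GHK}, being isomorphic to an $\cA$-variety. So Lemma \ref{lem:momentum} gives ($\Theta$). Moreover $a^\tr\circ\gamma$ has initial slope $\la\gamma'(0),p\ra$ and eventual slope $a^\tr(q)$. Convexity gives \eqref{eq:D} for every $q$.

Now let $B$ have a reddening sequence. Then so does $B^{\mathsf T}$: the matrix $-B^{\mathsf T}$ is conjugate to $B$ by $D$, and reversing a sequence accounts for the sign. The negative chamber is a cluster chamber on both sides. By \cite[Proposition 0.14]{GHKK}, ($\Theta$) holds and $\check U$ has a basis of theta functions $\check\vartheta_r$. Write $a=\sum c_r\check\vartheta_r$; then $c_p\ne0$.

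Let $q\in\pm\check Q$. In some mutated datum, $\vartheta_q$ is a monomial $z'^{q'}$ with $q'\in\check Q'$. In that datum $\check\vartheta_r$ is $\cz'^{\,r'}$ times a polynomial in the $\cz'^{\,-e'_k}$ with constant term $1$. Here $q'$ and $r'$ are obtained from $q$ and $r$ by the maps \eqref{eq:tau}. The $r'$ are distinct, so the extremal terms of $a$ cannot cancel, and
\[
 a^\tr(q)=\max_{c_r\ne0}\la q',r'\ra\ \ge\ \la q',p'\ra=\vartheta_q^\tr(p).
\]
Finally, $\check Q\cup-\check Q$ positively spans $M_\R$.
\end{proof}

\section{Liouville geometry}

Throughout this section $X$ is smooth and of finite type, and ($\Theta$) holds. On $T$ we write $z=\exp(u+i\theta)$. We normalize $d^c$ by $d^c\log|f|=d\arg f$, and denote the complex structure by $I$. The group $\Gamma$ acts by $\theta\mapsto\theta+2\pi\gamma$. It fixes the $z^{b_k}$, so it acts on $X$, and by the same formula on every cluster torus. Put $L_\gamma=\gamma L_+$ and $L=\bigsqcup_\gamma L_\gamma$.

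\subsection{Potentials and tori}

A \emph{potential} is a strictly plurisubharmonic function $\varphi$ on $X$, invariant under $\Gamma$ and complex conjugation, with the following growth. On some normal crossing compactification, near each point where the boundary is $\{w_1\cdots w_l=0\}$, the function $\varphi+\sum a_i\log|w_i|$ is smooth for some $a_i>0$. An example is $\varphi_0=\log\|(1,g_1,g_2,\dots)\|$, where the $g_j$ are real $\Gamma$-eigenfunctions generating $U$.

Potentials form a convex set. A compact family of them has no critical points near infinity, as one sees by differentiating along $\sum\operatorname{Re}w_i\partial_{w_i}$; compare \cite[Section 4]{Se}. So the Liouville domains $(\{\varphi\le c\},d^c\varphi)$, for $c\gg0$, are canonically deformation equivalent. For $\varphi_0$ we get the affine Liouville structure. Each $L_\gamma$ is fixed by an antiholomorphic involution preserving $\varphi$, so $d^c\varphi$ vanishes on it. It is closed in $X$ by Lemma \ref{lem:toric} below.

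We transport the brane structure of $L_+$ to $L_\gamma$ by $\gamma$. Then
\[
 R=\bigoplus_{\gamma\in\Gamma}HW^*(L_+,L_\gamma)
\]
is a $\Gamma$-graded ring, independent of the potential.

Put $F=z^{q_+}\vartheta_{-q_+}$. It is a polynomial in the $z^{b_k}$ with nonnegative coefficients and constant term $1$. It vanishes on $X\setminus T$, and any monomial times a high power of $F$ lies in $U$. Let $\bT_u=\{\log|z|=u\}$. Call $u$ \emph{deep} if $F(e^u)<2$. The deep points form a convex set, and include all points far inside $Q$.

\begin{lemma}\label{lem:toric}
Let $u_0$ be deep and let $\cF$ be a finite set of theta functions. There are a smooth projective toric variety $Y\supset T/\Gamma$, with polytope $P$ containing $0$ in its interior, a neighborhood of the closure of $L_+$ in $Y$, with preimage $\cU\subset T$, and a potential $\varphi$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
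\item $F$ and each $f\in\cF$ have no zeros on $\overline\cU$, and their tropicalizations are linear on the cones of $Y$.
\item Near $\overline\cU$ and near $\bT_{u_0}$ we have $\varphi=k_0\log|F|+\psi(u)$. Here $k_0>0$, and $dd^c\psi$ is a toric K\"ahler form on $Y$ with moment map $\mu=d\psi:Y\to P$.
\item $\bT_{u_0}$ is an exact Lagrangian for $d^c\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Delzant polytope $P$ for the lattice dual to $N^+$. Choose it to contain $0$ and the Newton polytopes of the $g_j$ in its interior, and with normal fan refining those of $F$ and of each $f\in\cF$. A positive Laurent polynomial, divided by a vertex monomial of its Newton polytope, is positive on the closure of $L_+$ in each corresponding affine chart. (For $f$, apply this to $f^{|\Gamma|}$.) This gives $\cU$ and (i). We may also arrange that $|F|\ge c\,e^{F^\tr(u)}\ge c>0$ on $\overline\cU$.

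Let $\psi=\log\|(c_qz^q)\|$, where $q$ runs over the lattice points of $P$, and the $c_q>0$ are chosen so that $d\psi(u_0)=0$. Choose $k_0$ with $F^{k_0-1}z^q\in U$ for these $q$. Then
\[
 \varphi_1=\log\|(c_qF^{k_0}z^q)\|=k_0\log|F|+\psi
\]
is strictly plurisubharmonic on $\{F\ne0\}\subset T$, and is $-\infty$ on the rest of $X$. On $\overline\cU\cup\bT_{u_0}$ the difference $\varphi_0-\varphi_1$ is bounded above. So the regularized maximum $\varphi=\rmax(\varphi_1,\varphi_0-C)$ satisfies (ii) for large $C$.

The function $\varphi$ is the pullback of a smooth, logarithmically homogeneous function on a punctured affine space, under the proper polynomial map $(c_qF^{k_0}z^q,1,g_j)$. Resolving the induced map to projective space shows that it is a potential. On $\bT_{u_0}$ we have $d^c\varphi=k_0\,d\arg F$, which is exact because $|F-1|<1$ there.
\end{proof}

Let $\bT=\bT_{u_0}$ be exact for a potential, with $u_0$ deep, and give it the translation invariant spin structure. It meets each $L_\gamma$ transversally in one point. So with coefficients in the universal local system $\C[N]$, each $HF(L_\gamma,\bT)$ is free of rank one. The action of $R$ on these groups is a $\Gamma$-graded ring homomorphism
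\[
 \rho_\s:R\longrightarrow\C[N^+].
\]
A triangle is counted with weight $\cz^r$, where $2\pi r$ is the change of $\theta$ along its side on $\bT$, traversed from $L_+$ to $L_\gamma$.

For fixed $u_0$, the potentials making $\bT_{u_0}$ exact form a convex set. The potential of Lemma \ref{lem:toric} can be chosen to vary smoothly with $u_0$. So by Moser's lemma $\rho_\s$ depends on neither choice. In the same way every mutated datum $\st$ gives a homomorphism $\rho_\st$ on the same ring $R$.

The rest of this section proves the following.

\begin{proposition}\label{prop:floer}
The ring $R$ is concentrated in degree zero, and $\rho_\s$ is injective. Moreover, let $\s'$ be adjacent to $\s$, let $\cF$ be a finite set of theta functions, and let $S\subset N^+$ be finite. Then there are $\xi_p\in R$, for $p\in S$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item The coefficient of $\cz^p$ in $\rho_\s(\xi_p)$ is $1$, and every exponent $r$ satisfies $p-r\in N\cap\sum_k\Q_{\ge0}e_k$.
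\item For $\st=\s$ and $\st=\s'$, every exponent $r$ of $\rho_\st(\xi_p)$ satisfies
\[
 \la\nu_\st(f),r\ra\le f^\tr(p)\qquad(f\in\cF),
\]
where the right side is computed in $\s$.
\end{enumerate}
\end{proposition}

We enlarge $\cF$ to contain $z^{q_+}$ and the $z^q$ for generators $q$ of the monoid $\check Q\cap M$. We take $u_0$ so deep that $|fz^{-\nu_\s(f)}-1|<1$ on $\bT$ for all $f\in\cF$, and choose $\bT'\subset T'$ in the same way. Then we fix $\varphi$ as in Lemma \ref{lem:toric}. On $\cU$ the symplectic form $\omega=dd^c\varphi$ is the toric form $d\mu\wedge d\theta$.

\subsection{Wrapping the positive locus}\label{sec:wrap}

Write $P=\{\ell_i\ge0\}$, where $\ell_i=a_i-\la\mu,v_i\ra$ and $v_i\in N^+$ is primitive. Put $A_i=a_i+k_0F^\tr(v_i)>0$. For small $\delta>0$ let
\[
 Z_\delta=\bigl\{z\in T:\theta\in2\pi N^++\operatorname{span}_\R\{v_i:\ell_i(z)\le\delta\}\bigr\}.
\]
The circle generated by $v_i$ fixes the divisor $\{\ell_i=0\}$. So as $\delta\to0$, the image of $Z_\delta$ in $Y$ shrinks to the closure of $L_+$. Also, for small $\delta$, the $v_i$ with $\ell_i(z)\le\delta$ span a cone of $Y$.

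We first make the primitive invariant under these circles. Let $\chi$ be a cutoff equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Writing $F=\sum F_qz^q$, put
\[
 \widetilde F=\sum_qF_qz^q\prod_{i\,:\,\la q,v_i\ra<F^\tr(v_i)}\chi(\ell_i/\delta).
\]
The terms being cut off vanish on the corresponding divisors, as sections of the line bundle of $F$. So $\widetilde F/F\to1$ uniformly on $\overline\cU$ as $\delta\to0$. Let $\eta$ be a conjugation invariant cutoff on $Y$, supported in our neighborhood and equal to $1$ near the closure of $L_+$. Take $\delta$ so small that $\eta=1$ near $Z_\delta$, and set
\[
 g=k_0\,\eta\,\arg(\widetilde F/F),\qquad\lambda=d^c\varphi+dg.
\]

The function $g$ is smooth on $Y$, vanishes on $L$, and is supported where some $\ell_i\le3\delta$. We may assume that it vanishes near $\bT$. In the toric metric $|dg|$ is bounded, while $|d\varphi|\to\infty$ at the boundary. So the Liouville fields of $d^c\varphi+s\,dg$, $0\le s\le1$, all increase $\varphi$ near infinity. We may therefore compute $R$ and $\rho_\s$ using $\lambda$.

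Near $Z_\delta$ we have $\lambda=\la\mu,d\theta\ra+k_0\,d\arg\widetilde F$. Where $\ell_i<2\delta$, this form is invariant under the circle $v_i$, and
\begin{equation}\label{eq:moment}
 \lambda(v_i)=A_iy_i,\qquad y_i:=1-\ell_i/A_i.
\end{equation}

Take $\varepsilon>0$ small, with $2\varepsilon A_i\le\delta$ for all $i$. Let $\beta$ be smooth and convex, zero on $(-\infty,1-\varepsilon]$ and positive beyond, with $\beta(1)=1$. Define a regularized maximum $H$ of the $y_i$ by $\sum_i\beta(y_i/H)=1$, with $H=0$ if no $y_i$ is positive. It is convex and homogeneous of degree one in $y$, smooth where positive, and at least $\max y_i$. We view it as a convex function on $P$. Where $H\ge1-\varepsilon$, its differential lies in the cone spanned by the $v_i$ with $\ell_i\le\delta$.

The set $P_0=\{H\le1-\varepsilon/2\}$ is a compact convex subset of the interior of $P$. Let $h$ be smooth and convex, zero on $(-\infty,1-\varepsilon]$, with slope one on $[1-\varepsilon/2,\infty)$. Let $\kappa$ be compactly supported in the interior of $P$ and positive definite quadratic on $P_0$. For $t>0$, and $\varepsilon'>0$ small depending on $t$, put
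\[
 K=t\,h(H)+\varepsilon'\kappa,\qquad L_t=\{\theta=dK(\mu)\}.
\]
The Lagrangians $\{\theta=s\,dK\}$, $0\le s\le1$, lie near $Z_\delta$, and give an exact isotopy from $L_+$ to $L_t$ inside $\cU$.

\begin{lemma}\label{lem:chords}
We have $R=\varinjlim_tHF^*(L_t,L)$. For $t$ outside a countable set, $L_t\cap L$ consists of finitely many transverse points $x_p$ of degree zero, labeled by distinct $p\in N^+$. Any given $p$ occurs for all large $t$. For $f\in\cF$, the branch of $\arg f$ on $L_t$ obtained by continuation from $L_+$ takes the value $2\pi f^\tr(p)$ at $x_p$.
\end{lemma}

\begin{proof}
Near infinity, $L_t$ is given by $\theta=t\sum_i(\partial H/\partial y_i)\,v_i/A_i$. By \eqref{eq:moment} and homogeneity,
\[
 \lambda|_{L_t}=t\sum_iy_i\,d(\partial H/\partial y_i)=0,\qquad\lambda(\partial_tL_t)=H\ge\tfrac12 .
\]
So the $L_t$ are conical at infinity, and are cofinal among wrappings of $L_+$ by \cite[Lemma 3.29]{GPS}.

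The intersection points are the solutions of $dK=2\pi p$ with $p\in N^+$. On $\{H\ge1-\varepsilon/2\}$, the vector $dH$ determines the gradient of $H$ in $y$, since the fan is simplicial. Two gradients of a convex homogeneous function, at points where it is positive, are equal if they are positively proportional. So $dH$ takes at most one value on each ray. Hence for $t$ outside a countable set and $\varepsilon'$ small, all solutions lie in the interior of $P_0$. There $K$ has positive definite Hessian, so each $p$ occurs at most once, and transversally. A given $p$ occurs for large $t$, because $K-2\pi\la\cdot,p\ra$ then has an interior minimum on $P_0$.

In the frame $(\partial_u,\partial_\theta)$, the tangent plane of $L_t$ at $x_p$ is the graph of $\operatorname{Hess}K\cdot\operatorname{Hess}\psi$. This matrix has positive eigenvalues. Scaling it towards zero preserves transversality to $L$. So $x_p$ has the degree of the minimum of a small perturbation, which is zero.

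For the last claim, $p$ is within $O(\varepsilon')$ of the cone spanned by the $v_i$ with $\ell_i(x_p)\le\delta$. Being a lattice point, it lies in that cone. We must compute the change of $\arg f$ along the path $\theta=2\pi sp$, $0\le s\le1$, at fixed $\mu$. The possible values form a discrete set. Move $\mu$ along a segment to the face of $P$ dual to the cone; the path stays in $Z_\delta$, where $f\ne0$. In the limit $f$ is dominated by monomials $z^q$ with $\la q,p\ra=f^\tr(p)$.
\end{proof}

\subsection{The argument principle}

Fix $t$, and let $W=\{\varphi\le c\}$ with $c$ large. In particular, the interior of $W$ should contain $\bT_u$ for all $u$ in a convex set containing $u_0$ and the $u(x_p)$. Choose an $\omega$-compatible $J_0$, equal to $I$ outside $\cU$ and on $\{\varphi\le c-1\}$, such that outside $W$ the Liouville field of $\lambda$ is a positive multiple of the gradient of $\varphi$. This is possible because $I$ has that property away from the support of $g$.

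We use small domain-dependent perturbations $J$ of $J_0$, supported in $\cU\cap\operatorname{int}W$. These achieve transversality, since all our curves have a side on $L\subset\cU$. By the integrated maximum principle \cite[Lemma 7.2]{AS}, $J$-curves in $X$ with our boundary conditions stay in $W$.

The complex $CF(L_t,L)$ has no differential. During the isotopy from $L_+$ to $L_t$, the intersection with $\bT$ remains one transverse point, so continuation identifies the generators of $HF(L_+,\bT)$ and $HF(L_t,\bT)$. Thus $\rho_\s(x_p)$ is the weighted count of $J$-triangles with a corner at $x_p$ and sides on $L_t$, $L$ and $\bT$.

\begin{lemma}\label{lem:arg}
Let $f\in\cF$. A triangle with corner $x_p$ and weight $\cz^r$ meets $\{f=0\}$ in $f^\tr(p)-\la\nu_\s(f),r\ra$ points. A strip with input $x_p$ and output $x_{p'}$ meets it in $f^\tr(p)-f^\tr(p')$ points. All these points count positively.
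\end{lemma}

\begin{proof}
Near $\{f=0\}$ we have $J=I$, so on any curve $f$ is holomorphic near its zeros. The oriented boundary of a triangle runs along $L_t$ from $\bT$ to $x_p$, along $L$ back to $\bT$, and then along $\bT$ in the class $-r$. Up to small errors which cancel, $\arg f$ changes on the three sides by $2\pi f^\tr(p)$, by $0$, and by $-2\pi\la\nu_\s(f),r\ra$. The computation for strips is the same.
\end{proof}

This gives the inequality (b) for $\st=\s$. Taking $f=z^q$ with $q\in\check Q$ gives $p-r\in\sum\Q_{\ge0}e_k$, and $p-r\in N$ by the $\Gamma$-grading. Taking $f=z^{q_+}$ shows that $r=p$ exactly when the triangle lies in $T$.

\begin{lemma}\label{lem:lead}
The number of triangles in $T$ with corner $x_p$ is odd.
\end{lemma}

\begin{proof}
On all of $T$, the toric form $dd^c\psi$ tames $J$ and vanishes on $L_t$, on $L$, and on every $\bT_u$. Move $u$ along the segment from $u_0$ to $u(x_p)$, and consider the triangles in $T$ with third side on $\bT_u$. They lift to the universal cover of $T$. There the three Lagrangians are contractible, and each pair meets transversally in one point. So the triangles form a single homotopy class of index zero and bounded toric area, and there is no bubbling or breaking.

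The triangles stay in $W$. Off $\overline\cU$, the function $z^{q_+}$ is holomorphic and nonzero on them. By the minimum principle, $|z^{q_+}|$ is bounded below by its minimum on the union of $\overline\cU\cap W$ and the tori $\bT_u$, which is a compact subset of $T$. So the triangles stay in a compact subset of $T$. For a generic path of $J$, the parametrized moduli space is a compact cobordism.

At $u=u(x_p)$ the three corners coincide and the area is zero, so the only triangle is constant. The same area argument shows that its linearized operator is injective. Having index zero, it is regular.
\end{proof}

Let $\xi_p\in R$ be the class of $x_p$, for $t$ large, divided by the nonzero signed count of these triangles. This proves (a). The $\rho_\s(x_p)$ have distinct leading exponents, so $\rho_\s$ is injective on each $HF(L_t,L)$, and hence on $R$.

\subsection{The adjacent torus}

It remains to prove (b) for $\st=\s'$. Let $\varphi_{\s'}$ be a potential for which $\bT'$ is exact. For $\varepsilon_0$ small and $C$ large, the potential
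\[
 \varphi'=\rmax(\varepsilon_0\varphi_{\s'}+C,\ \varphi)
\]
equals its first argument near $\bT'$, and equals $\varphi$ outside a compact set $\Xi$. We make the choices above after this one, so that $\ell_i>3\delta$ on $\Xi\cap\overline\cU$ for all $i$, and $\varphi<c-1$ on $\Xi$.

The forms $\lambda_s=\lambda+s\,d^c(\varphi'-\varphi)$, $0\le s\le1$, are Liouville, their differentials tame $J_0$, and $\bT'$ is exact for $\lambda_1$. Their Moser isotopy $\phi_s$ is supported in $\Xi$ and preserves $L$. In $\Xi$ the Lagrangian $L_t$ is $O(\varepsilon')$-close to $L_+$, and hence so is $\phi_s(L_t)$. So Lemma \ref{lem:arg} holds for $J_0$-strips on $(\phi_s(L_t),L)$. It also holds for triangles on $(\phi_1(L_t),L,\bT')$, with $\nu_{\s'}$ in place of $\nu_\s$. These triangles compute $\rho_{\s'}$.

The identification $HF(L_t,L)\cong HF(\phi_1(L_t),L)$ is the continuation map for the path $\phi_s^*J_0$, and need not preserve the basis. We claim that it preserves the subspaces
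\[
 V_p=\operatorname{span}\{x_{p'}:f^\tr(p')\le f^\tr(p)\ \text{for all }f\in\cF\}.
\]
Fix $s$, and suppose that continuation maps defined by structures arbitrarily close to $\phi_s^*J_0$ have a nonzero entry from $x_p$ to $x_{p'}$. Gromov compactness gives a chain of $\phi_s^*J_0$-strips from $x_p$ to $x_{p'}$. By Lemma \ref{lem:arg}, $x_{p'}\in V_p$. The claim follows by subdividing $[0,1]$.

Since $\xi_p\in V_p$, the triangle inequality of Lemma \ref{lem:arg} for $\bT'$ gives (b). This completes the proof of Proposition \ref{prop:floer}. \qed

\section{Mirror symmetry}

\begin{theorem}\label{thm:datum}
Let $\s$ be a datum for which $X$ and $\check X$ are smooth and of finite type. Assume $(\Theta)$, and assume either \textup{(D)} or that $\check U$ is generated by cluster monomials. Then $R\cong\check U$, and $\Fuk(X)\simeq\Coh(\cX)$ with $L_+\mapsto\cO$. For every mutated datum $\st$, the map $\rho_\st$ is restriction to the chart $\check T_\st$, up to a translation of that torus.
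\end{theorem}

In using Proposition \ref{prop:floer}, we always include in $\cF$ theta functions whose indices positively span $M_\R$, both for $\s$ and for $\s'$. Then (b) and \eqref{eq:pointed} give:
\begin{equation}\label{eq:mono}
 \text{if $p$ lies in the chamber of $\st$, then $\rho_\st(\xi_p)$ is a nonzero multiple of $\cz^p$.}
\end{equation}
Here $\st$ is $\s$ or $\s'$, and $p$ is written in the coordinates of $\st$. The multiple is nonzero because $\rho_\st$ is injective. In particular $R$ is a commutative domain, and each $\rho_\st$ identifies its fraction field with $\C(N^+)$.

\subsection{Exchange relations}

Let $\s'=\mu_k\s$, and write $\rho$ and $\rho'$ for the two homomorphisms.

\begin{lemma}\label{lem:exchange}
There are a character $\zeta$ of $N^+$ and a constant $c\ne0$ such that
\[
 \rho\rho'^{-1}(\cz^r)=\zeta(r)\,\cz^r\,(c+\cz^{e_k})^{\la b_k,r\ra}\qquad(r\in N^+).
\]
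Moreover $\rho(R)$ contains an element $\cz^r(c+\cz^{e_k})$ with $\la b_k,r\ra=1$.
\end{lemma}

\begin{proof}
For $i\le m$ choose $q_i\in M$ with $\la q_i,e_j\ra=-d\,\delta_{ij}$ for some $d>0$, and include $\vartheta_{q_i}$ in $\cF$. For $l\gg0$ put
\[
 p^\pm=\pm p_k+l\sum_{j\le m,\ j\ne k}p_j .
\]
Then $p^+\in Q$ and $\tau(p^+)=p^+$, while $\tau(p^-)=p^--e_k\in Q'$. The $p_i$ with $i\ne k$ lie in both chambers and are fixed by $\tau$.

Apply Proposition \ref{prop:floer} to $(\s,\s')$. By \eqref{eq:mono}, for $i\ne k$ both $\rho(\xi_{p_i})$ and $\rho'(\xi_{p_i})$ are nonzero multiples of $\cz^{p_i}$. Also $\rho'(\xi_{p^-})$ is a nonzero multiple of $\cz^{p^--e_k}$.

Let $p^--\sum n_je_j$ be an exponent of $\rho(\xi_{p^-})$, so $n_j\ge0$. Since $l\gg0$, formula \eqref{eq:edge} gives $\vartheta_{q_i}^\tr(p^-)=\la q_i,p^-\ra+d\,\delta_{ik}$. So (b) gives $n_i\le\delta_{ik}$. As $e_k$ is primitive,
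\[
 \rho(\xi_{p^-})=\cz^{p^--e_k}(c+\cz^{e_k})
\]
for some $c\in\C$. The vectors $p^--e_k$ and $p_i$, $i\ne k$, form a basis of $N^+$. This proves everything except that $c\ne0$.

Now apply Proposition \ref{prop:floer} to $(\s',\s)$, at the point $p^+$. We get $\xi\in R$ such that $\rho'(\xi)$ contains the monomial $\cz^{p^+}$, by (a), while $\rho(\xi)$ is a multiple of $\cz^{p^+}$, by \eqref{eq:mono}. If $c=0$, then $\rho\rho'^{-1}$ permutes monomials up to scalars, and sends $\cz^{p^+}$ to a multiple of $\cz^{p^+-e_k}$. This is a contradiction.
\end{proof}

\subsection{The ring}

The $e_k$ are linearly independent. So we may rescale $\rho=\rho_\s$ by a character of $N^+$ to make $c=1$ for all $m$ mutations at once. Lemma \ref{lem:exchange} then says that, up to translation, $\rho\rho'^{-1}$ is the transition map \eqref{eq:xmut}. Thus $\rho(R)$ is Laurent in all adjacent charts, that is,
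\[
 \rho(R)\subset\check U.
\]

Suppose that, after rescaling, $\rho_\st$ is the restriction of $\rho$ to $\check T_\st$. Apply Lemma \ref{lem:exchange} to $\st$ and a neighbor. The element $\cz^r(c+\cz^{e_k})$ lies in $\check U$, so it is divisible by $1+\cz^{e_k}$, and $c=1$. By induction, every $\rho_\st$ is restriction to $\check T_\st$ up to translation.

We show that $\rho(R)=\check U$. By \eqref{eq:mono}, $\rho(R)$ contains all cluster monomials, which settles one of our two cases. In the other case, for $w\ge0$ put
\[
 \check U_w=\{a\in\check U:a^\tr(q)\le w\ \text{for }q\in\mathcal Q\},\qquad
 S_w=\{p\in N^+:\vartheta_q^\tr(p)\le w\ \text{for }q\in\mathcal Q\}.
\]
The set $S_w$ is finite, because $\mathcal Q$ positively spans and $\vartheta_q^\tr\ge\la q,\cdot\ra$. By (D), it contains the leading exponent of every nonzero element of $\check U_w$. So $\dim\check U_w\le|S_w|$.

Apply Proposition \ref{prop:floer} with $S=S_w$, and with $\cF$ containing $\vartheta_q$ for $q\in\mathcal Q$. The $\rho(\xi_p)$ are linearly independent by (a), and lie in $\check U_w$ by (b). So they span $\check U_w$. These spaces exhaust $\check U$.

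\subsection{Generation}

Let $\cB\subset\Fuk(X)$ be the full subcategory on the $L_\gamma$. Its morphisms are concentrated in degree zero, and $\Hom(L_\gamma,L_{\gamma'})$ is the part of $\check U$ of degree $\gamma'-\gamma$. So $\cB$-modules are $\Gamma$-graded $\check U$-modules. As $\check X$ is smooth, $\Perf\cB\simeq\Coh(\cX)$, with $L_+\mapsto\cO$.

We check the hypotheses of Proposition \ref{prop:gen}. Lemma \ref{lem:indec} applies to $X$: the form $\Omega$ is a wedge of logarithmic differentials, so it has at most simple poles. Let $V\subset\cX$ be the union of the images of $\check T$ and the $m$ adjacent charts. Its complement has codimension at least two, by Lemma \ref{lem:basic} for $\check X$. The image of $\check T_\st$ is $\Spec\C[N]$, which parametrizes the rank one local systems on the exact torus $\bT_\st$.

A point $y\in V$ thus gives a compact object $P$ of $\Fuk(X)$, supported on one of these tori, and so a proper module. By the description of $\rho_\st$, its restriction to $\cB$ is $\cO_y$, after a shift. Both $\Ext^*(P,P)=H^*(\bT_\st;\C)$ and $\Ext^*(\cO_y,\cO_y)$ are exterior algebras on $n$ generators of degree one. A class in $H^1(\bT_\st;\C)$ is a first order deformation of the local system. It restricts to the self-extension of $\cO_y$ given by the corresponding tangent vector to the chart. So restriction is an isomorphism in degree one, and hence in all degrees.

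Therefore $\cB$ split-generates, and Theorem \ref{thm:datum} is proved. \qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:sym}}

Let $\s$ be the datum of $\tB$. If $B$ is skew-symmetric, the mutable part of $\tB_E^\vee$ is $-B^{\mathsf T}=B$. So $\check X$ is smooth and of finite type by Lemma \ref{lem:coeff}. In Theorem \ref{thm:sym} this is assumed. In all cases Proposition \ref{prop:cluster} supplies the remaining hypotheses of Theorem \ref{thm:datum}. That theorem and its proof give the equivalence and the assertions about $L_+$ and the tori.

If $\cX(\tB^\vee)$ is a scheme, the finite group acts freely, and $\cX(\tB^\vee)=\Spec U(\s^\vee)$ is smooth. The dual of $\s^\vee$ is $\s$, which is already saturated, so the mirror of $\s^\vee$ is $\cA(\tB)$. The hypotheses pass from $B$ to $B^{\mathsf T}$. Applying Proposition \ref{prop:cluster} and Theorem \ref{thm:datum} to $\s^\vee$ gives $\Fuk(\cX(\tB^\vee))\simeq\Coh(\cA(\tB))$. \qed

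\end{document}
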